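\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}
\title{Linear extension of Sobolev functions of first and second order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46E35, 31C15, 42B37}
\maketitle

\section{Introduction}

\subsection{Overview}

Fix $1<p<\infty$. Let $W^{m,p}(\R^n)$ be the Sobolev space of real functions, and let $L^{m,p}(\R^n)$ be its homogeneous version, with seminorm $\|\nabla^m u\|_p$. We use quasicontinuous representatives, which are determined quasi-everywhere (q.e.), that is, off a set of zero $(m,p)$-capacity. If $mp>n$ they are continuous and are determined everywhere. If $X$ is one of the two spaces and $E\subset\R^n$ is a Borel set, let $X(E)$ be the space of restrictions to $E$, identified when they agree q.e., with
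\[
\|f\|_{X(E)}=\inf\{\|u\|_{X}: u|_E=f\}.
\]
An \emph{extension operator} is a linear map $T:X(E)\to X(\R^n)$ such that $(Tf)|_E=f$. We prove that in orders one and two a bounded extension operator always exists.

\begin{theorem}\label{main}
Let $m\in\{1,2\}$, $n\ge1$ and $1<p<\infty$, and let $E\subset\R^n$ be any Borel set.
\begin{enumerate}
\item There is an extension operator $W^{m,p}(E)\to W^{m,p}(\R^n)$ of norm at most $C(n,p)$.
\item There is an extension operator $L^{m,p}(E)\to L^{m,p}(\R^n)$ of norm at most $C(n,p)$.
\end{enumerate}
\end{theorem}

For $p=2$ one can use an orthogonal projection, and for $p>n$ the result is due, in every order, to Fefferman, Israel and Luli \cite{FIL}. The new range is $1<p\le n$, $p\neq2$. To our knowledge the problem was open there for $m=1$, and also for $m=2$ even for finite subsets of the plane. The next subsection reviews the earlier results, and the third gives a consequence for the spaces $W^{1,p}_0(\Omega)$. We do not settle the case $m\ge3$, $p\le n$.

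The method shares its use of tree capacities with the work of Arcozzi, Rochberg, Sawyer and Wick on Hankel forms on the Dirichlet space \cite{ARSW}. They solve a capacity problem on a dyadic tree, where the capacity obeys a recursion and the extremal is a flow. They then rebuild the extremal in the continuous domain from one smooth function for each vertex, and they bound the resulting errors by tree capacities. Our construction is similar in outline, but uses the approximate extremal to carry data instead of to localize a bilinear form.

The proof occupies Sections 2 and 3. We first reduce to finitely many weighted conditions. The capacity recursion attaches to each dyadic cube a rate, and the flow attaches to it an average of the data. Going from large cubes to small ones, we move the extension toward that average at that rate. The norm of the result is bounded by a weighted sum of differences of the data, and a Hardy inequality along the flow bounds this sum by the norm of any competing extension. That settles $m=1$. For $m=2$ each average must be given a slope, and the data prescribe slopes only in certain directions. We find the slopes by solving a vector valued problem of first order, by induction on the number of prescribed directions.

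\subsection{Other Extension Theorems}

The question goes back to Whitney. For $C^m(\R^n)$ and arbitrary sets, bounded extension operators were constructed by Fefferman \cite{F}. For Sobolev spaces with $p>n$, Shvartsman treated $m=1$ \cite{S1}, Israel \cite{I} and Shvartsman \cite{S2} treated $m=n=2$, and \cite{FIL} covers all $m$ and $n$. These proofs use the continuity of $\nabla^{m-1}u$, which fails when $p\le n$.

The results known to us for $p\le n$ either restrict the set or lose in the exponent. Jonsson and Wallin \cite{JW} assume Ahlfors regularity. Rychkov \cite{R}, and Vodop'yanov and Tyulenev \cite{VT}, assume a lower bound for Hausdorff content. For general compact sets and $m=1$, Tyulenev \cite{T} obtains extensions in $W^{1,p-\varepsilon}$.

For $L^{2,p}(\R^2)$ with $1<p<2$, Drake, Fefferman, Ren and Skorobogatova \cite{DFRS} treat finite subsets of a line. Fefferman and Klartag \cite{FK} solve a model problem on radially symmetric weighted trees. Carruth and Israel \cite{CI1,CI2} deduce the result for certain fractal planar sets, and relate the planar problem to the tree problem.

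Several features of our proof have precedents in this work. Random walks on trees are used in \cite{FK}, and averages against a sequence of measures on $E$ are used in \cite{VT,T}. The induction in Section 3 is a simple relative of the inductions over sets of multi-indices in \cite{F,FIL}. The use of dyadic potentials goes back to Hedberg and Wolff \cite{HW}.

\subsection{Reformulation in Terms of Projections}

If $T$ is an extension operator, then $u\mapsto u-T(u|_E)$ projects onto the functions that vanish q.e.\ on $E$. So Theorem \ref{main} says that these subspaces are uniformly complemented. For $m=1$ this has the following consequence.

\begin{corollary}
Let $\Omega\subset\R^n$ be any nonempty open set and $1<p<\infty$. Then $W_0^{1,p}(\Omega)$ is the range of a projection on $W^{1,p}(\R^n)$ of norm at most $C(n,p)$. It is isomorphic to $L^p(0,1)$, and so has an unconditional basis.
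\end{corollary}

\begin{proof}
By the Havin--Bagby theorem \cite[Ch.~9]{AH}, $W_0^{1,p}(\Omega)$ consists of the functions in $W^{1,p}(\R^n)$ that vanish q.e.\ off $\Omega$. This gives the projection.

Bessel potentials identify both $W^{1,p}(\R^n)$ and $W^{1,p}(\R^n/\varepsilon\mathbb Z^n)$ with $L^p(0,1)$. For small $\varepsilon$ choose $\chi,\tilde\chi\in C_c^\infty(\Omega)$ with $\sum_{j\in\mathbb Z^n}\chi(\cdot+\varepsilon j)=1$ and $\tilde\chi\chi=\chi$. The map $f\mapsto\chi f$ from the periodic space to $W_0^{1,p}(\Omega)$ has the bounded left inverse $u\mapsto\sum_j(\tilde\chi u)(\cdot+\varepsilon j)$. Thus each of $L^p$ and $W_0^{1,p}(\Omega)$ is isomorphic to a complemented subspace of the other. Since $L^p\cong\ell^p(L^p)$, Pe\l czy\'nski's decomposition method shows that they are isomorphic.
\end{proof}

\section{Preliminary Steps in the Proof}

Throughout, $m\in\{1,2\}$ and $p'=p/(p-1)$. Implied constants depend only on $n$, $p$ and, for $\R^d$-valued functions, on $d$. Let $\cT$ be the tree of half-open dyadic subcubes of the root $Q_0=[0,1)^n$, and let $\cT_N$ consist of those of side $2^{-N}$. We write $\ell_Q$ for the side of $Q$, $\hat Q$ for its parent, $aQ$ for the closed concentric dilate, and $\av{u}_Q$ for the mean of $u$. Put
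\[
w_Q=\ell_Q^{\,n-mp}.
\]
Let $\cP$ be the polynomials of degree less than $m$. Let $L_Qu\in\cP$ be the polynomial whose derivatives of order less than $m$ have the same means over $Q$ as those of $u$.

We use Auerbach's lemma: a normed space of dimension $k$ has a basis of unit vectors whose coordinate functionals have norm one. In particular, a $k$-dimensional subspace of a normed space is the range of a projection of norm at most $k$.

\subsection{The Proof of (2) Given (1)}

First let $E$ be bounded. By scaling and translation we may assume $E\subset Q_0$. Then the two trace spaces contain the same functions. Let $T$ be given by (1), let $\Pi$ project $W^{m,p}(E)$ onto $\cP|_E$ with norm at most $n+1$, and let $\rho:\cP|_E\to\cP$ be a linear right inverse of restriction. The map $f\mapsto\rho\Pi f+T(f-\Pi f)$ is an extension operator. If $u|_E=f$, then Poincar\'e's inequality and a cutoff give $\|f-L_{Q_0}u\|_{W^{m,p}(E)}\lesssim\|\nabla^mu\|_p$. Since $f-\Pi f=(1-\Pi)(f-L_{Q_0}u)$, the required bound follows.

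For general $E$, let $T_j$ be the operator just obtained for $E_j=E\cap B(0,j)$. The functions $T_jf-L_{Q_0}T_jf$ are bounded in $W^{m,p}$ of every ball. Let $Uf$ be their weak limit along a fixed free ultrafilter. Then $U$ is linear and $\|\nabla^mUf\|_p\lesssim\|f\|_{L^{m,p}(E)}$. Each $\cP|_{E_i}$ is finite dimensional, hence weakly closed, so $f-Uf$ agrees on $E_i$ with a polynomial. The polynomials with this property form a decreasing sequence of affine subspaces of $\cP$, which must have a common point. With $\rho$ as before, $f\mapsto Uf+\rho(f-(Uf)|_E)$ is the required operator.

\subsection{Reduction to a Finite Problem}

A \emph{weighted family of order $m$} is a finite nonempty set $\Lambda$, together with cubes $Q_\lambda$ of a single generation $\cT_N$, $N\ge1$, and weights $\omega_\lambda>0$, such that
\begin{equation}\label{small}
\sum_{\lambda:\,Q_\lambda=Q}\omega_\lambda\le w_Q\qquad(Q\in\cT_N).
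\end{equation}
The following result is proved in Section 3.

\begin{theorem}\label{finite}
Given a weighted family of order $m$ and points $y_\lambda\in\overline{Q_\lambda}$, put $A_\lambda u=(L_{Q_\lambda}u)(y_\lambda)$ and
\[
J(u,f)=\|\nabla^mu\|_p^p+\sum_\lambda\omega_\lambda|A_\lambda u-f_\lambda|^p .
\]
There is a linear map $f\mapsto F$ from $\R^\Lambda$ to $L^{m,p}(\R^n)$ such that $J(F,f)\lesssim J(u,f)$ for all $f$ and all $u\in L^{m,p}(\R^n)$.
\end{theorem}

We first pass to the full norm. Write $Au=(A_\lambda u)_\lambda$, and define a norm on $\R^\Lambda$ by
\[
K(f)=\inf_u\big(\|u\|_{W^{m,p}}+\|Au-f\|_{\ell^p(\omega)}\big).
\]
Let $\chi$ be a smooth cutoff equal to $1$ on $Q_0$, and put $F_1=\chi(F-L_{Q_0}F)$. Then $\|F_1\|_{W^{m,p}}\lesssim K(f)$. Hence $AL_{Q_0}F=f+(AF-f)-AF_1$ has $K$-norm $\lesssim K(f)$. Expand it as $\sum t_if^i$ in an Auerbach basis of $(A\cP,K)$, and fix $u_i$ that attain $K(f^i)=1$ within a factor $2$. The function $\tilde F=F_1+\sum t_iu_i$ is linear in $f$ and satisfies
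\begin{equation}\label{full}
\|\tilde F\|_{W^{m,p}}+\|A\tilde F-f\|_{\ell^p(\omega)}\lesssim K(f).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(1), given Theorem \ref{finite}]
Take a uniformly smooth partition of unity $\{\chi_j\}$, and uniformly smooth cutoffs $\tilde\chi_j$ with $\tilde\chi_j\chi_j=\chi_j$, supported inside translates $U_j$ of $Q_0$ that have bounded overlap. Operators $T_j$ for the sets $E\cap U_j$ give the operator $\sum\tilde\chi_jT_j(\chi_jf)$ for $E$. So we may assume that $E\subset Q_0$, and that $E$ has positive capacity.

For a finite positive measure $\sigma$ and $Q\in\cT$ put
\[
I_Q\sigma=\sum_{P\subset Q}\ell_P^m\,\frac{\sigma(P)}{|P|}\,1_P .
\]
Let $\cM$ be the set of $\sigma$ carried by $E$ with $I_{Q_0}\sigma\in L^{p'}$. Restrictions of measures in $\cM$ are in $\cM$. For smooth $u$, telescope the polynomials $L_Pu$ over the cubes $P\subset Q$ that contain a given point, and use the $L^1$ Poincar\'e inequality. This gives
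\begin{equation}\label{trace}
\int_Q|u-L_Qu|\,d\sigma\lesssim\|\nabla^mu\|_{L^p(Q)}\|I_Q\sigma\|_{p'} .
\end{equation}
Hence $\sigma\in\cM$ vanishes on sets of capacity zero. Since a norm convergent sequence has a q.e.\ convergent subsequence, \eqref{trace} holds for all $u\in W^{m,p}$, and $u\mapsto\int u\,d\sigma$ is continuous.

Conversely, every Borel subset of $E$ of positive capacity carries a nonzero $\sigma\in\cM$. If $mp>n$, a point mass will do. If $mp\le n$, the set carries a nonzero measure whose Bessel potential of order $m$ is in $L^{p'}$ \cite[Ch.~2]{AH}. As $m<n$, that potential dominates a constant multiple of $I_{Q_0}\sigma$. It follows that
\begin{equation}\label{test}
u=0\text{ q.e.\ on }E\quad\Longleftrightarrow\quad\int u\,d\sigma=0\text{ for all }\sigma\in\cM .
\end{equation}

Fix $N\geq1$. Let $\Lambda$ be the set of $Q\in\cT_N$ that carry a probability measure in $\cM$. For each of them choose such a measure $\sigma_Q$ that minimizes $\|I_Q\sigma_Q\|_{p'}$ within a factor $2$. Let $y_Q$ be its barycenter and put $\omega_Q=\|I_Q\sigma_Q\|_{p'}^{-p}$. Since $I_Q\sigma_Q\ge\ell_Q^m/|Q|$ on $Q$, condition \eqref{small} holds.

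For $f\in W^{m,p}(E)$ put $f_Q=\int f\,d\sigma_Q$, and let $T_Nf$ be the function in \eqref{full} for these data. Let $u|_E=f$. Then $f_Q-A_Qu=\int(u-L_Qu)\,d\sigma_Q$, so \eqref{trace} gives $\sum\omega_Q|A_Qu-f_Q|^p\lesssim\|\nabla^mu\|_p^p$. Therefore $H=H_N=T_Nf-u$ satisfies
\begin{equation}\label{HN}
\|T_Nf\|_{W^{m,p}}^p+\|H\|_{W^{m,p}}^p+\sum_{Q\in\Lambda}\omega_Q|A_QH|^p\lesssim\|u\|_{W^{m,p}}^p .
\end{equation}

We claim that $\int H_N\,d\sigma\to0$ for every $\sigma\in\cM$. Write
\[
\int H\,d\sigma=\sum_{Q\in\Lambda}\Big(\int_Q(H-L_QH)\,d\sigma+\sigma(Q)A_QH+\int_Q(L_QH-A_QH)\,d\sigma\Big).
\]
The choice of $\sigma_Q$ gives $\sigma(Q)\le2\omega_Q^{1/p}\|I_Q\sigma\|_{p'}$. By \eqref{trace}, \eqref{HN} and H\"older's inequality, the first two sums are $\lesssim\|u\|_{W^{m,p}}\|\sum_{Q\in\cT_N}I_Q\sigma\|_{p'}$, which tends to zero. The third sum vanishes if $m=1$. If $m=2$, then on $Q$
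\[
|L_QH-A_QH|\lesssim2^{-N}|\av{\nabla H}_Q|\lesssim2^{-N}\Big(\|\nabla H\|_p+\sum_{P\supset Q}\ell_P\av{|\nabla^2H|}_P\Big).
\]
So the third sum is at most a constant times
\[
\|u\|_{W^{2,p}}\Big(2^{-N}\sigma(Q_0)+\Big\|\sum_{\ell_P\ge2^{-N}}\frac{2^{-N}}{\ell_P}\,\ell_P^2\frac{\sigma(P)}{|P|}1_P\Big\|_{p'}\Big),
\]
which tends to zero by dominated convergence. This proves the claim.

Let $Tf$ be the weak limit of $T_Nf$ along a fixed free ultrafilter. Then $T$ is linear, it is bounded by \eqref{HN}, and $(Tf)|_E=f$ by the claim and \eqref{test}.
\end{proof}

\subsection{Tree Capacity}

For the rest of Section 2 fix a weighted family of order $m$. Put $\Lambda_Q=\{\lambda:Q_\lambda\subset Q\}$, and call $Q$ \emph{occupied} if $\Lambda_Q\ne\emptyset$. Two cubes $Q,R\in\cT$ of equal size are \emph{adjacent} if their closures meet, and \emph{near} if $9Q\cap9R\ne\emptyset$. Both relations allow $Q=R$.

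Starting from generation $N$ and moving toward the root, define
\begin{gather*}
\Sigma_Q=\sum_{Q_\lambda=Q}\omega_\lambda\quad(Q\in\cT_N),\qquad
\Sigma_Q=\sum_{\hat R=Q}C_R\quad(\ell_Q>2^{-N}),\\
c_Q=\min\{1,\Sigma_Q/w_Q\},\qquad\kappa_Q=c_Q^{1/(p-1)},\\
\bar\kappa_Q=\max\{\kappa_R:R\text{ adjacent to }Q\},\qquad C_Q=(1-\bar\kappa_Q/4)\,c_Qw_Q .
\end{gather*}
Below generation $N$ set $c_Q=0$. This imitates the recursion for tree capacities, which in the setting of \cite{ARSW} reads $C_Q=\Sigma_Q/(1+\Sigma_Q)$. We have adapted it to the exponent $p$, and we let a cube be screened by its neighbors as well as by itself.

Call $Q$ \emph{full} if $c_Q=1$. A \emph{boundary cube} is a full cube that is the root, or has a parent or a child that is not full. Full cubes in $\cT_N$ are boundary cubes.

For occupied $Q\subset P$ put
\[
\theta_Q=C_Q/\Sigma_Q,\qquad\Theta(Q,P)=\prod_{Q\subsetneq S\subset P}\theta_S .
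\]
For $\lambda\in\Lambda_P$ put $\mu_P(\lambda)=\omega_\lambda\theta_{Q_\lambda}\Theta(Q_\lambda,P)/C_P$. By induction $\mu_P$ is a probability measure on $\Lambda_P$. These measures form a flow:
\begin{equation}\label{flow}
C_P\,\mu_P(\lambda)=\Theta(Q,P)\,C_Q\,\mu_Q(\lambda)\qquad(\lambda\in\Lambda_Q,\ Q\subset P).
\end{equation}

We also need a majorant of $\kappa$ that decreases slowly. Let $b=(8/9)^{1/(p-1)}$ and $\eta=\min\{1,(p-1)^{-2}\}$, and define
\[
\tau_{Q_0}=1,\qquad\tau_Q=\max\{\bar\kappa_Q,\,b\,\tau_{\hat Q}\},\qquad v_Q=(c_Q\tau_Q^{1-p})^\eta=(\kappa_Q/\tau_Q)^{(p-1)\eta},
\]
with $v_Q=0$ below generation $N$. Then $v_Q\le1$, with $v_Q=\tau_Q=1$ on full cubes. On occupied cubes the choice of $\eta$ gives
\begin{equation}\label{v}
c_Q\tau_Q^{1-p}\le v_Q,\qquad\kappa_Qv_Q^{1-p}\le\tau_Q .
\end{equation}

A nonnegative sequence $(\beta_Q)$ is \emph{Carleson} if $\sum_{Q\subset R}\beta_Q|Q|\lesssim|R|$ for all $R\in\cT$. Such a sequence is bounded. For $\gamma\ge0$ on $\cT$ put $\gamma^*=\sup_Q\gamma_Q1_Q$. Summing over the maximal cubes with $\gamma_Q>t$ and integrating in $t$ gives
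\begin{equation}\label{embed}
\sum_Q\beta_Q|Q|\gamma_Q^r\lesssim\|\gamma^*\|_r^r\qquad(0<r<\infty).
\end{equation}
A Carleson sequence stays Carleson if $\beta_Q$ is replaced by the sum of $\beta$ over the children of $Q$, or over the cubes near $Q$. The same holds for $\sum_{j\geq0}\rho^j\beta_{Q^{(j)}}$, where $Q^{(j)}$ is the $j$th ancestor and $\rho<1$ is fixed, because $\sum_{Q\subset R}\beta_{Q^{(j)}}|Q|\lesssim(1+j)|R|$.

The Appendix contains the proof of the next lemma.

\begin{lemma}\label{tree}
For occupied cubes the following hold.
\begin{enumerate}
\item We have $1\lesssim\theta_Q\le1-\bar\kappa_Q/4$, with equality on the right unless $Q$ is full. Also $\kappa_Q\lesssim\kappa_{\hat Q}$, and $\kappa_R\lesssim\tau_P$ if $R$ is near $P$.
\item For each $t>0$, with constants depending also on $t$,
\[
\sum_{P:\,P\supset Q}\tau_P\,\Theta(Q,P)^t\lesssim1,\qquad
\sum_{Q:\,Q_\lambda\subset Q\subset P}\tau_Q\,\Theta(Q,P)^t\lesssim1 .
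\]
\item The restriction of $v$ to the cubes that are not full is Carleson. So is the indicator of the set of boundary cubes.
\end{enumerate}
\end{lemma}

\subsection{Smooth Approximate Extremals and Capacity Estimates}

For $Q\ne Q_0$ put $a_Q=\kappa_Q$, and choose a smooth $\varphi_Q$ with $0\le\varphi_Q\le1$, equal to $1$ on $7Q$, supported in $9Q$, and with $|\nabla^j\varphi_Q|\lesssim\ell_Q^{-j}$ for $j\le2$. For the root put $a_{Q_0}=1$ and $\varphi_{Q_0}\equiv1$. These enlargements are chosen so that
\begin{equation}\label{nest}
9Q\subset7S'\quad\text{whenever $Q\subsetneq S$ and $S'$ is adjacent to $S$.}
\end{equation}
The function $1-\prod_{Q\ne Q_0}(1-a_Q\varphi_Q)$ is our analog of the approximate extremal of \cite{ARSW}. We insert data into it as follows.

Suppose that for each occupied $Q$ and each $\lambda\in\Lambda_Q$ we are given a polynomial $G_{Q,\lambda}$ of degree less than $m$, possibly vector valued. Put $G_Q=\sum_\lambda\mu_Q(\lambda)G_{Q,\lambda}$. List the occupied cubes in order of nonincreasing size. Begin with $F=0$, and for each $Q$ in turn replace
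\begin{equation}\label{step}
F\quad\text{by}\quad F+a_Q\varphi_Q\,(G_Q-F).
\end{equation}
From now on $F$ denotes the final function, and $F^Q$ denotes the function just before the turn of $Q$. The map $(G_{Q,\lambda})\mapsto F$ is linear.

To state the estimate for $F$ we need some weights, none of which depends on the data. Put
\[
\pi_Q=\prod_{\ell_R<\ell_Q}(1-a_R\varphi_R),
\]
where $R$ runs over occupied cubes. Put $o_Q=\av{\pi_Q}_{9Q}$ if $Q$ is full, and $o_Q=1$ otherwise. We claim that
\begin{equation}\label{overlap}
\sum_{Q\text{ full}}1_{9Q}\,\pi_Q\lesssim1 .
\end{equation}
Fix $x$, and let $j_1<\dots<j_M$ be the positive generations containing a full cube $R$ with $x\in9R$. By \eqref{nest} and Lemma \ref{tree}(1), the parent of such an $R$ has $1-a_{\hat R}\varphi_{\hat R}(x)\le\rho$ for a fixed $\rho\in(0,1)$. So $\pi_Q(x)\le\rho^{M-i-1}$ for $Q$ of generation $j_i$. Each generation contributes a bounded number of terms, and \eqref{overlap} follows.

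By \eqref{overlap}, the restriction of $o$ to the full cubes is Carleson. Define
\[
k_P=\min\Big\{1,\ o_P+\sum_{\hat Q=P}o_Q\Big\}
\]
if $P$ is full and is not a boundary cube, and $k_P=1$ otherwise. By Lemma \ref{tree}(3), the restriction of $k$ to the full cubes is Carleson too.

A \emph{link} is a quadruple $\xi=(P,R,\lambda,\lambda')$ with $R$ near $P$, $\lambda\in\Lambda_P$ and $\lambda'\in\Lambda_R$. Its weight is
\[
\nu_\xi=k_P\,C_P\,\tau_P^{1-p}\,a_R^p\ \mu_P(\lambda)\,\mu_R(\lambda').
\]
Finally, put $\|G\|_Q=\sum_{j<m}\ell_Q^j\sup_{9Q}|\nabla^jG|$ and
\[
D_\xi=\max_{Q:\,Q_\lambda\subset Q\subset P}\|G_{Q,\lambda}-G_{R,\lambda'}\|_Q .
\]

\begin{proposition}\label{extend}
The function $F$ satisfies
\[
\|\nabla^mF\|_p^p+\sum_\lambda\omega_\lambda\|F-G_{Q_\lambda,\lambda}\|_{Q_\lambda}^p\lesssim\sum_\xi\nu_\xi D_\xi^p .
\]
\end{proposition}

\begin{proof}
For occupied $Q\ne Q_0$ put $e_Q=\|G_Q-F^Q\|_Q$ and $t_Q=\kappa_Q\ell_Q^{-m}e_Q$. Since $\nabla^mG_Q=0$, the step \eqref{step} multiplies the derivative of order $m$ by $1-a_Q\varphi_Q$ and adds a term that is $O(t_Q1_{9Q})$. Hence
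\[
|\nabla^mF|\lesssim\sum_{Q\ne Q_0}t_Q1_{9Q}\,\pi_Q .
\]

Consider first the cubes that are not full. Let $\psi\ge0$ with $\|\psi\|_{p'}=1$. H\"older's inequality gives
\[
\sum t_Q\int_{9Q}\psi\lesssim\Big(\sum t_Q^pv_Q^{1-p}|Q|\Big)^{1/p}\Big(\sum v_Q|Q|\av{\psi}_{9Q}^{p'}\Big)^{1/p'} .
\]
The last factor is bounded, by Lemma \ref{tree}(3), \eqref{embed} and the maximal theorem. By \eqref{v},
\[
t_Q^pv_Q^{1-p}|Q|=\kappa_Qv_Q^{1-p}c_Qw_Qe_Q^p\lesssim\tau_QC_Qe_Q^p .
\]
For the full cubes, \eqref{overlap} and H\"older's inequality give $\|\sum t_Q1_{9Q}\pi_Q\|_p^p\lesssim\sum o_Qt_Q^p|Q|$, and there $t_Q^p|Q|\lesssim C_Qe_Q^p$. Altogether,
\begin{equation}\label{grad}
\|\nabla^mF\|_p^p\lesssim\sum_{Q\ne Q_0}o_Q\tau_QC_Qe_Q^p .
\end{equation}

Next we estimate $e_Q$. We have $F^Q=\sum_R\alpha_RG_R$, summed over the cubes listed before $Q$. Here $\alpha_R$ is $a_R\varphi_R$ times the product of the factors $1-a_S\varphi_S$ for the cubes $S$ listed between $R$ and $Q$, and $\sum_R\alpha_R=1$. Let $P\supset Q$ have the same size as $R$. Then $\alpha_R$ and its gradient vanish on $9Q$ unless $R$ is near $P$.

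For each $S$ with $Q\subsetneq S\subsetneq P$ choose $S'$ adjacent to $S$ with $\kappa_{S'}=\bar\kappa_S$. By \eqref{nest}, the factor belonging to $S'$ equals the constant $1-\bar\kappa_S$ on $9Q$. The other factors take values in $[0,1]$. On $9Q$ the norms of their gradients have sum $O(\ell_Q^{-1})$, since only boundedly many factors of each generation are nonconstant there. Thus
\[
\|\alpha_R\|_Q\lesssim a_R\,\Gamma(Q,P),\qquad\Gamma(Q,P)=\prod_{Q\subsetneq S\subsetneq P}(1-\bar\kappa_S).
\]
If one of these $S$ is full, then $\Gamma(Q,P)=0$. Otherwise $1-\bar\kappa_S\le(1-\bar\kappa_S/4)^4=\theta_S^4$ for each of them. Since $\theta_P\gtrsim1$, in both cases
\begin{equation}\label{damp}
\Gamma(Q,P)\lesssim\Theta(Q,P)^2 .
\end{equation}
In particular $\sum_{P\supset Q}\tau_P\Gamma(Q,P)\lesssim1$, by Lemma \ref{tree}(2). Apply H\"older's inequality to $F^Q-G_Q=\sum\alpha_R(G_R-G_Q)$ to get
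\begin{equation}\label{eQ}
e_Q^p\lesssim\sum_{P\supset Q}\Gamma(Q,P)\,\tau_P^{1-p}\sum_{R\text{ near }P}a_R^p\,\|G_R-G_Q\|_Q^p .
\end{equation}
By convexity, $\|G_R-G_Q\|_Q^p\le\sum_{\lambda,\lambda'}\mu_Q(\lambda)\mu_R(\lambda')D^p_{(P,R,\lambda,\lambda')}$. Insert this in \eqref{grad} and use \eqref{flow}. The coefficient of $D_\xi^p$ is then at most a constant times
\[
C_P\tau_P^{1-p}a_R^p\,\mu_P(\lambda)\mu_R(\lambda')\sum_{Q:\,Q_\lambda\subset Q\subset P}o_Q\tau_Q\frac{\Gamma(Q,P)}{\Theta(Q,P)} .
\]
The last sum is bounded, by \eqref{damp} and Lemma \ref{tree}(2). If $P$ is full and is not a boundary cube, all its children are full, so only $P$ and one child contribute to the sum. In every case the sum is $\lesssim k_P$. This proves the bound for $\nabla^mF$.

For the other term let $Q=Q_\lambda$. The final function $F$ has the same form as $F^Q$, with all occupied cubes taking part. So \eqref{eQ} also bounds $\|F-G_{Q,\lambda}\|_Q^p$, once $G_Q$ is replaced by $G_{Q,\lambda}$. By Lemma \ref{tree}(1) and \eqref{flow},
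\[
\omega_\lambda\lesssim C_Q\mu_Q(\lambda)=C_P\mu_P(\lambda)/\Theta(Q,P).
\]
It remains to see that $\Gamma(Q,P)/\Theta(Q,P)\lesssim k_P$. The ratio is bounded by \eqref{damp}. If $P$ is full and is not a boundary cube, the ratio vanishes unless $Q$ is a child of $P$. In that case $o_Q=1$, because $Q\in\cT_N$, and so $k_P=1$.
\end{proof}

\subsection{A Hardy Inequality on Trees}

The next estimate shows that the weights $\nu_\xi$ are not too large.

\begin{proposition}\label{hardy}
Let $\gamma\ge0$ on $\cT$ and $\epsilon\ge0$ on $\Lambda$. Put
\[
\delta_P(\lambda)=\epsilon_\lambda+\sum_{Q_\lambda\subset Q\subset P}\ell_Q^m\gamma_Q,\qquad
\delta_\xi=\delta_P(\lambda)+\delta_R(\lambda')
\]
for $\xi=(P,R,\lambda,\lambda')$. Then
\[
\sum_\xi\nu_\xi\delta_\xi^p\lesssim\|\gamma^*\|_p^p+\sum_\lambda\omega_\lambda\epsilon_\lambda^p .
\]
\end{proposition}

\begin{proof}
Put $k_P^*=k_P+\sum_{R\text{ near }P}k_Rv_R$. The sequence $k_Rv_R$ is Carleson, so $k^*$ is bounded and its restriction to the full cubes is Carleson.

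Since $a_R\lesssim\tau_P$ for near cubes, the sum of $\nu_\xi$ over $(R,\lambda')$ is $\lesssim k_P\tau_PC_P\mu_P(\lambda)$. For $R\ne Q_0$, \eqref{v} gives
\[
C_P\tau_P^{1-p}a_R^p\le v_P\,w_R\,c_R\,\kappa_R\lesssim v_P\,\tau_RC_R .
\]
So the sum of $\nu_\xi$ over $(P,\lambda)$ is $\lesssim k_R^*\tau_RC_R\mu_R(\lambda')$. This is also true for $R=Q_0$, where $P=Q_0$. It therefore suffices to bound
\[
\sum_Pk_P^*\tau_PC_P\sum_{\lambda\in\Lambda_P}\mu_P(\lambda)\,\delta_P(\lambda)^p .
\]

The terms $\epsilon_\lambda$ contribute $\lesssim\sum_\lambda\omega_\lambda\epsilon_\lambda^p\sum_{P\supset Q_\lambda}\tau_P\Theta(Q_\lambda,P)$, and the inner sum is bounded by Lemma \ref{tree}(2). For the other terms, H\"older's inequality and the same lemma, with $t=(p'-1)/2$, give
\[
\Big(\sum_{Q_\lambda\subset Q\subset P}\ell_Q^m\gamma_Q\Big)^p\lesssim\sum_{Q_\lambda\subset Q\subset P}\ell_Q^{mp}\gamma_Q^p\,\tau_Q^{1-p}\,\Theta(Q,P)^{-1/2}.
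\]
By \eqref{flow}, $C_P\mu_P(\Lambda_Q)=\Theta(Q,P)C_Q$. Using \eqref{v}, these terms therefore contribute at most a constant times
\[
\sum_Q|Q|\,\gamma_Q^p\,v_Qz_Q,\qquad z_Q=\sum_{P\supset Q}k_P^*\tau_P\,\Theta(Q,P)^{1/2}.
\]
By \eqref{embed} we need only show that $v_Qz_Q$ is Carleson.

Lemma \ref{tree}(2) gives $z_Q\lesssim1$, and then Lemma \ref{tree}(3) takes care of the cubes that are not full. On a boundary cube $z_Q\lesssim1\le k_Q^*$. Any other full cube has a full parent, so
\[
z_Q=k_Q^*+\theta_{\hat Q}^{1/2}z_{\hat Q}\le k_Q^*+(3/4)^{1/2}z_{\hat Q}.
\]
Iterating until a boundary cube is reached gives $z_Q\lesssim\sum_j(3/4)^{j/2}(k^*1_{\rm full})_{Q^{(j)}}$ for full $Q$. The right side is Carleson.
\end{proof}

We will take $\gamma$ to be
\[
\gamma_Q(u)=\av{|\nabla^mu|^q}_{21Q}^{1/q},\qquad q=\max\{1,np/(n+p)\}<p .
\]
The maximal theorem gives $\|\gamma(u)^*\|_p\lesssim\|\nabla^mu\|_p$. The Poincar\'e inequality gives
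\begin{equation}\label{poin}
\|L_Qu-L_Ru\|_Q\lesssim\ell_Q^m\gamma_Q(u)\qquad\text{if $R$ is a child of $Q$ or is near $Q$.}
\end{equation}
For $m=1$ the Sobolev--Poincar\'e inequality also gives
\begin{equation}\label{sob}
\av{|u-\av{u}_Q|^p}_Q^{1/p}\lesssim\ell_Q\gamma_Q(u).
\end{equation}

\section{The Main Extension Estimate}

We begin with the vector valued problem, in which only some components of the unknown function are prescribed. It rests on a comparison of two projections.

\begin{lemma}\label{angles}
Let $\Pi,\Pi'$ be orthogonal projections of rank $r<d$ in $\R^d$. There are at most $r$ numbers $s_i\in(0,1]$, orthogonal projections $\Pi_i$ of rank $r+1$, and matrices $B_i,B_i'$ of norm at most $2$, such that
\[
s_i\Pi_i=B_i\Pi+B_i'\Pi',\qquad|(\Pi-\Pi')x|\le2\sum_is_i|\Pi_ix|\quad(x\in\R^d).
\]
\end{lemma}

\begin{proof}
Write the singular value decomposition of $M=\Pi'(1-\Pi)$ as $Mx=\sum_is_i(x\cdot\mathbf e_i)\mathbf e_i'$ with $s_i>0$. The unit vectors $\mathbf e_i$ are orthogonal to the range of $\Pi$. Put $\Pi_ix=\Pi x+(x\cdot\mathbf e_i)\mathbf e_i$. Then
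\[
s_i\Pi_ix=s_i\Pi x+\big((\Pi'x-\Pi'\Pi x)\cdot\mathbf e_i'\big)\mathbf e_i ,
\]
which is the first assertion. For the second, write $\Pi-\Pi'=(1-\Pi')\Pi-M$. The squared Hilbert--Schmidt norms of $(1-\Pi')\Pi$ and of $M$ both equal $r-\operatorname{tr}\Pi\Pi'$. Hence $|(1-\Pi')\Pi x|\le\sum s_i|\Pi x|\le\sum s_i|\Pi_ix|$. Also $|Mx|\le\sum s_i|\Pi_ix|$.
\end{proof}

\begin{proposition}\label{vector}
Let $1\le r\le d$. Suppose we are given finitely many cubes $Q_\lambda\in\cT$, arbitrary weights $\omega_\lambda>0$, and orthogonal projections $\Pi_\lambda$ of rank $r$ in $\R^d$. For $u\in L^{1,p}(\R^n;\R^d)$ and data $g_\lambda\in\R^d$ put
\[
\mathcal J(u,g)=\|\nabla u\|_p^p+\sum_\lambda\omega_\lambda\av{|\Pi_\lambda u-g_\lambda|^p}_{Q_\lambda}.
\]
There is a linear map $g\mapsto V$ such that $\mathcal J(V,g)\lesssim\mathcal J(u,g)$ for all $u$ and $g$.
\end{proposition}

\begin{proof}
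If there are no cubes, take $V=0$. Otherwise we may assume $g_\lambda=\Pi_\lambda g_\lambda$, since the orthogonal part of $g_\lambda$ contributes the same error for every $u$.

Choose $N$ large. Replace each $\lambda$ by one copy for each $Q\in\cT_N$ inside $Q_\lambda$, with weight $\omega_\lambda|Q|/|Q_\lambda|$. This does not change $\mathcal J$. The total weight in a cube of $\cT_N$ is now $O(2^{-Nn})$, with a constant independent of $N$, whereas $w_Q=2^{-N(n-p)}$ for $m=1$. So for large $N$ we have a weighted family of order one, and we use its links.

Fix $u$ and $g$, and write $\mathcal J=\mathcal J(u,g)$. For any function $Z$ write $Z_\lambda=\av{Z}_{Q_\lambda}$. Put $\epsilon_\lambda=|\Pi_\lambda u_\lambda-g_\lambda|$, so that $\sum\omega_\lambda\epsilon_\lambda^p\le\mathcal J$. For a link $(P,R,\lambda,\lambda')$, telescope from $Q_\lambda$ up to $P$, across to $R$, and down to $Q_{\lambda'}$. By \eqref{poin}, \eqref{sob} and Proposition \ref{hardy}, every $Z$ with $\|\nabla Z\|_p^p\lesssim\mathcal J$ satisfies
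\begin{equation}\label{links}
\sum_\xi\nu_\xi\Big(\epsilon_\lambda^p+\epsilon_{\lambda'}^p+|Z_\lambda-Z_{\lambda'}|^p+\av{|Z-Z_\lambda|^p}_{Q_\lambda}\Big)\lesssim\mathcal J .
\end{equation}

We use downward induction on $r$. If $r=d$, then $|g_\lambda-g_{\lambda'}|\le\epsilon_\lambda+\epsilon_{\lambda'}+|u_\lambda-u_{\lambda'}|$. Let $V$ be the function of Proposition \ref{extend} for $G_{Q,\lambda}=g_\lambda$. Then \eqref{links} with $Z=u$ gives $\mathcal J(V,g)\lesssim\mathcal J$.

Now let $r<d$. For each link $\xi$ apply Lemma \ref{angles} to $\Pi_\lambda$ and $\Pi_{\lambda'}$, obtaining $s_{\xi i}$, $\Pi_{\xi i}$, $B_{\xi i}$ and $B_{\xi i}'$. Form a problem of rank $r+1$, indexed by the pairs $(\xi,i)$, with cube $Q_\lambda$, weight $\nu_\xi s_{\xi i}^p$, projection $\Pi_{\xi i}$, and data
\[
g'_{\xi i}=s_{\xi i}^{-1}\big(B_{\xi i}\,g_\lambda+B'_{\xi i}\,g_{\lambda'}\big).
\]
Pairs of weight zero are omitted. Only the data depend on $g$, and they do so linearly. Call the new functional $\mathcal J'$. We have
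\[
s_{\xi i}\big(\Pi_{\xi i}u(x)-g'_{\xi i}\big)=B_{\xi i}\big(\Pi_\lambda u(x)-g_\lambda\big)+B'_{\xi i}\big(\Pi_{\lambda'}u(x)-g_{\lambda'}\big).
\]
The right side is $O(\epsilon_\lambda+\epsilon_{\lambda'}+|u(x)-u_\lambda|+|u_\lambda-u_{\lambda'}|)$. So \eqref{links} gives $\mathcal J'(u,g')\lesssim\mathcal J$.

By induction there is $V'$, linear in $g$, with $\mathcal J'(V',g')\lesssim\mathcal J$. Put $Z=u-V'$. Then $\|\nabla Z\|_p^p\lesssim\mathcal J$. By Lemma \ref{angles}, Jensen's inequality and the two bounds for $\mathcal J'$,
\begin{equation}\label{rot}
\sum_\xi\nu_\xi|(\Pi_\lambda-\Pi_{\lambda'})Z_\lambda|^p\lesssim\sum_{\xi,i}\nu_\xi s_{\xi i}^p|\Pi_{\xi i}Z_\lambda|^p\lesssim\mathcal J .
\end{equation}

We now correct $V'$. Put $h_\lambda=g_\lambda-\Pi_\lambda V'_\lambda$. Since $|h_\lambda-\Pi_\lambda Z_\lambda|=\epsilon_\lambda$,
\[
|h_\lambda-h_{\lambda'}|\le\epsilon_\lambda+\epsilon_{\lambda'}+|Z_\lambda-Z_{\lambda'}|+|(\Pi_\lambda-\Pi_{\lambda'})Z_\lambda| .
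\]
Thus $\sum\nu_\xi|h_\lambda-h_{\lambda'}|^p\lesssim\mathcal J$, by \eqref{links} and \eqref{rot}. Let $F$ be the function of Proposition \ref{extend} for $G_{Q,\lambda}=h_\lambda$, and set $V=V'+F$. Then $V$ is linear in $g$, $\|\nabla V\|_p^p\lesssim\mathcal J$, and
\[
\Pi_\lambda V-g_\lambda=\Pi_\lambda(F-h_\lambda)+\Pi_\lambda(V'-V'_\lambda).
\]
Proposition \ref{extend} controls the first term. For the second, \eqref{small} and Poincar\'e's inequality give
\[
\sum_\lambda\omega_\lambda\av{|V'-V'_\lambda|^p}_{Q_\lambda}\lesssim\sum_{Q\in\cT_N}w_Q\ell_Q^p\av{|\nabla V'|^p}_Q\le\|\nabla V'\|_p^p .
\]
Hence $\mathcal J(V,g)\lesssim\mathcal J$. The induction has at most $d$ steps, so the constant depends only on $n$, $p$ and $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
We use the links of the given family of order $m$. Fix $u$ and $f$. Put $J=J(u,f)$ and $\epsilon_\lambda=|A_\lambda u-f_\lambda|$, and define $\delta$ as in Proposition \ref{hardy} with $\gamma=\gamma(u)$. Then
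\begin{equation}\label{delta}
\sum_\xi\nu_\xi\delta_\xi^p\lesssim J .
\end{equation}
Since $y_\lambda\in\overline Q$ whenever $Q\supset Q_\lambda$, \eqref{poin} gives $|f_\lambda-L_Pu(y_\lambda)|\lesssim\delta_P(\lambda)$. Use this at both ends of a link, and use \eqref{poin} once more to pass from $P$ to $R$. We obtain
\begin{equation}\label{diff}
\big|f_\lambda-f_{\lambda'}-L_Ru(y_\lambda)+L_Ru(y_{\lambda'})\big|\lesssim\delta_\xi .
\end{equation}

If $m=1$, then $L_Ru$ is constant and \eqref{diff} says that $|f_\lambda-f_{\lambda'}|\lesssim\delta_\xi$. We take $G_{Q,\lambda}=f_\lambda$, so that $D_\xi\lesssim\delta_\xi$.

Let $m=2$, and put $Y_\xi=y_\lambda-y_{\lambda'}$. Then $|Y_\xi|\lesssim\ell_R$, and \eqref{diff} reads $|f_\lambda-f_{\lambda'}-\av{\nabla u}_R\cdot Y_\xi|\lesssim\delta_\xi$. By \eqref{sob}, applied to $\nabla u$, we may replace the mean by the function:
\begin{equation}\label{slope}
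\av{|f_\lambda-f_{\lambda'}-\nabla u\cdot Y_\xi|^p}_R\lesssim\delta_\xi^p .
\end{equation}

Apply Proposition \ref{vector} with $d=n$ and $r=1$, indexed by the links with $Y_\xi\ne0$ and $\nu_\xi>0$. To such a link assign the cube $R$, the weight $\nu_\xi|Y_\xi|^p$, the projection onto the line through $Y_\xi$, and the datum $(f_\lambda-f_{\lambda'})Y_\xi/|Y_\xi|^2$. By \eqref{slope} and \eqref{delta}, the competitor $\nabla u$ has $\mathcal J\lesssim J$. So we obtain a vector field $V$, linear in $f$, such that with $V_Q=\av{V}_Q$
\begin{equation}\label{V}
\|\nabla V\|_p^p+\sum_\xi\nu_\xi\,|f_\lambda-f_{\lambda'}-V_R\cdot Y_\xi|^p\lesssim J .
\end{equation}
Here the links with $Y_\xi=0$ are included, by \eqref{slope} and \eqref{delta}.

The field $V$ need not be a gradient. We use it only to define
\[
G_{Q,\lambda}(x)=f_\lambda+V_Q\cdot(x-y_\lambda).
\]
For a link $\xi$ and $Q_\lambda\subset Q\subset P$ we have
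\[
G_{Q,\lambda}(x)-G_{R,\lambda'}(x)=\big(f_\lambda-f_{\lambda'}-V_R\cdot Y_\xi\big)+(V_Q-V_R)\cdot(x-y_\lambda).
\]
The last term has $\|\cdot\|_Q$-norm at most a constant times
\[
\ell_Q|V_Q-V_R|\lesssim\ell_Q\sum_{Q\subset S\subset P}\ell_S\av{|\nabla V|}_{21S}\le\sum_{Q_\lambda\subset S\subset P}\ell_S^2\av{|\nabla V|}_{21S}.
\]
Apply Proposition \ref{hardy} with $\gamma_S=\av{|\nabla V|}_{21S}$ and $\epsilon=0$. Together with \eqref{V} this gives $\sum\nu_\xi D_\xi^p\lesssim J$.

For both values of $m$ we now have polynomials $G_{Q,\lambda}$, linear in $f$, with $G_{Q,\lambda}(y_\lambda)=f_\lambda$ and $\sum\nu_\xi D_\xi^p\lesssim J$. Let $F$ be the function of Proposition \ref{extend}. Since
\[
|A_\lambda F-f_\lambda|=|A_\lambda(F-G_{Q_\lambda,\lambda})|\lesssim\|F-G_{Q_\lambda,\lambda}\|_{Q_\lambda},
\]
that proposition gives $J(F,f)\lesssim J$.
\end{proof}

This completes the proof of Theorem \ref{main}. For $m\ge3$ the same scheme would require a version of Proposition \ref{vector} of order $m-1$. The differences formed in its induction would then mix values with derivatives, and we do not know how to handle such conditions.

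\section{Appendix on Tree Capacities}

\begin{proof}[Proof of Lemma \ref{tree}]
(1) If $Q$ is not full, then $\Sigma_Q=c_Qw_Q$ and $\theta_Q=1-\bar\kappa_Q/4$. If $Q$ is full, then $\bar\kappa_Q=1$ and $C_Q=\frac34w_Q$. In that case $w_Q\le\Sigma_Q\le2^{mp}w_Q$, by \eqref{small} in generation $N$ and by $C_R\le w_R$ in earlier generations. This gives the bounds for $\theta_Q$.

Next, $\Sigma_{\hat Q}\ge C_Q\ge\frac34c_Qw_Q$, so $c_Q\lesssim c_{\hat Q}$ and $\kappa_Q\lesssim\kappa_{\hat Q}$. Let $R$ be near $P$. If their generation is less than $4$, then $\tau_P\ge b^3$. Otherwise their fourth ancestors are adjacent, and
\[
\kappa_R\lesssim\kappa_{R^{(4)}}\le\bar\kappa_{P^{(4)}}\le\tau_{P^{(4)}}\le b^{-4}\tau_P .
\]

(2) Sum the inequality $\tau_S\le\bar\kappa_S+b\,\tau_{\hat S}$ over $Q\subset S\subsetneq P$. Since $\tau$ and $\bar\kappa$ are at most $1$, we get
\[
(1-b)\sum_{Q\subset S\subset P}\tau_S\le2+\sum_{Q\subsetneq S\subset P}\bar\kappa_S .
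\]
Together with $\theta_S\le e^{-\bar\kappa_S/4}$ this gives
\[
\Theta(Q,P)\lesssim\exp\Big(-\frac{1-b}{4}\sum_{Q\subset S\subset P}\tau_S\Big).
\]
Both estimates now follow from $\sum_ix_ie^{-c(x_0+\dots+x_i)}\le1/c$, which holds for all $x_i\ge0$ and $c>0$.

(3) Let $Q$ be a cube that is not full and has generation less than $N$. Write $\operatorname{avg}$ for the average over its children $R$. Then
\[
c_Qw_Q=\Sigma_Q\ge\tfrac34\sum_Rc_Rw_R=\tfrac34\,2^{mp}\,w_Q\operatorname{avg}c_R .
\]
As $mp>1$, this gives $\operatorname{avg}c_R\le\frac23c_Q$. Also $\tau_R^{1-p}\le\frac98\tau_Q^{1-p}$, by the choice of $b$. Since $\eta\le1$, Jensen's inequality yields
\[
\operatorname{avg}v_R\le(3/4)^\eta\,v_Q .
\]
This is trivially true in generation $N$ and below.

Put $\Delta_Q=v_Q-\operatorname{avg}v_R$ for every $Q$. Then $\Delta_Q\gtrsim v_Q$ if $Q$ is not full, and $\Delta_Q\ge0$ if $Q$ is full, because then $v_Q=1$. The sum $\sum_{Q\subset P}\Delta_Q|Q|$ telescopes to $v_P|P|\le|P|$. So $\Delta$ is Carleson, and hence so is the restriction of $v$ to the cubes that are not full.

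Finally, let $Q\ne Q_0$ be a boundary cube. If $\hat Q$ is not full, then $v_{\hat Q}\ge c_{\hat Q}^\eta\gtrsim1$ by (1). If a child $R$ is not full, then either $v_R\ge1/2$ or $\Delta_Q\ge2^{-n-1}$. Each of these three alternatives describes a Carleson family of cubes $Q$, by the previous paragraph.
\end{proof}

\end{document}
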